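\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ov}{\overline}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Hyperbolicity in arbitrary characteristic]{Hyperbolicity of general hypersurfaces\\ in arbitrary characteristic}
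\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the algebraic form of Kobayashi's conjecture in every characteristic: the hypersurfaces of degree $d\geq 4\cdot 10^5N^4$ in $\PP^N$ that are algebraically hyperbolic fill a set containing a dense Zariski open set.
In particular, a general hypersurface of such a degree over the algebraic closure of a finite field contains no rational or elliptic curve.
We obtain polynomial bounds also for general divisors on an arbitrary smooth projective variety.
Furthermore, by degenerating to hypersurfaces whose equations are built from Frobenius powers, we find degrees $d\leq 400N^3$ for which a general complex hypersurface is Kobayashi hyperbolic.
\end{abstract}

\maketitle

\section{Introduction}

Kobayashi \cite{Kob70} conjectured that a general complex hypersurface of large degree in $\PP^N$ is hyperbolic, and this was proved by Siu \cite{Siu15} and Brotbek \cite{Bro17}.
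Such a hypersurface contains no rational or elliptic curves.
In characteristic $p>0$ rational curves are harder to exclude, for even a smooth hypersurface of general type may be covered by them.
The best known examples are the Fermat surfaces of degree $p^n+1$, which are unirational \cite{Shi74}.

Our aim is to prove Kobayashi's conjecture in positive characteristic.
Following Demailly \cite{Dem97}, we call a projective variety $X\subset\PP^N$ over an algebraically closed field $k$ \emph{algebraically hyperbolic} if there is an $\eps>0$ such that
\[ 2g(C)-2\geq \eps\deg(C) \]
for every integral curve $C\subset X$, where $g(C)$ is the geometric genus.
The word \emph{general} will always refer to a dense Zariski open set of parameters.

\begin{thm}[see Theorem~\ref{thm:graph}]\label{thm:main}
Let $k$ be an algebraically closed field of any characteristic, and let $N\geq3$.
Then a general hypersurface of degree $d\geq 4\cdot10^5N^4$ in $\PP^N_k$ is algebraically hyperbolic.
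\end{thm}

The bound does not depend on the characteristic, and the field may be $\ov\FF_p$.
It follows that over a large finite field almost all hypersurfaces of such a degree are geometrically free of rational and elliptic curves (Corollary~\ref{cor:finite}).
The theorem extends to general divisors on any smooth projective variety, with a bound that is again quartic in the dimension (Corollary~\ref{cor:ambient}).

What we actually prove is that a certain line bundle is ample.
This condition is open over $\Spec\ZZ$, and over $\CC$ it implies Kobayashi hyperbolicity.
Thus one example in characteristic $p$ settles the same degree in characteristic zero.
The Frobenius map provides examples of lower degree, which lead to the following result.

\begin{thm}[see Theorem~\ref{thm:frob} and Corollary~\ref{cor:degrees}]\label{thm:complex}
Let $N\geq3$.
A general complex hypersurface of degree $d$ in $\PP^N$ is Kobayashi hyperbolic in each of the following cases.
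\begin{enumerate}[\upshape (i)]
\item $d\geq 720N^4$.
\item $d=4Nnq+10N$, where $n\geq1$ and $q$ is a prime power with $2q\geq 99N^2$.\\
The least degree of this form is at most $400N^3$.
\end{enumerate}
\end{thm}

In characteristic zero, curves on \emph{very general} hypersurfaces, that is, on those outside a countable union of proper closed sets, were studied by Clemens, Ein and Voisin \cite{Cle86,Ein88,Voi96}.
In characteristic $p$, Riedl and Woolf \cite{RW18} showed that a general hypersurface of degree $d>N$ is not uniruled, and that a very general one of degree $d\geq2N-1$ contains no rational curve.
The latter statement gives no information over $\ov\FF_p$, where countably many proper closed sets can exhaust all points.
Open conditions are available in large codimension, through the ampleness of the cotangent bundle \cite{BD18,Xie18}, but a hypersurface of dimension at least two never has ample cotangent bundle.

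Over $\CC$, Brotbek's method was made effective by Deng \cite{Den20}, with a bound that grows faster than exponentially.
The best bound known to us is that of B\'erczi and Kirwan \cite{BK24}, namely $d\geq16(2N-3)^3(10N-11)\sim 1280N^4$, which rests on non-reductive geometric invariant theory and on \cite{RY22}.
Theorem~\ref{thm:complex} lowers the leading constant, and for the degrees in item~(ii) it lowers the exponent.
We do not obtain a cubic bound for all degrees, nor the expected linear one.

We follow the strategy of Brotbek \cite{Bro17}: Wronskians define a line bundle on a compactified space of jets, and its positivity is checked on a sum of high powers of monomials with general polynomial coefficients.
Sums of powers of monomials were used earlier by Masuda and Noguchi \cite{MN96}, and our compactification is the curvilinear Hilbert scheme (see \cite{Ber17}).
The new point is to take jets that are \emph{longer than the number of terms in the equation}.
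On every such jet the terms satisfy fewer than $2N$ independent linear relations.
We choose the terms so that a few linear conditions of small degree single out, among these relations, the one given by the equation.
An elementary estimate of heights then takes the place of Nakamaye's theorem in \cite{Bro17}.

In Section~\ref{sec:wronskian} we introduce the Wronskian bundle and show that its ampleness implies hyperbolicity.
Section~\ref{sec:relations} contains the two estimates on linear relations.
We apply them in Section~\ref{sec:graph} to hypersurfaces attached to a graph, and in Section~\ref{sec:frob} to hypersurfaces built from Frobenius powers.

\section{The Wronskian bundle}\label{sec:wronskian}

Fix integers $N\geq3$ and $r\geq2$.
Let $R$ be the scheme whose points with values in a ring $A$ are the closed immersions $\Spec A[t]/(t^r)\to\PP^N_A$.
It is an open subscheme of the scheme of $(r-1)$-jets of $\PP^N_\ZZ$, and so it is integral and smooth of relative dimension $Nr$ over $\ZZ$.
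Sending an immersion to its origin and its image defines a morphism
\[ R\longrightarrow \PP^N_\ZZ\times\Hilb^r(\PP^N_\ZZ). \]
Let $J$ be the closure of its image, with the reduced structure.
Then $J$ is flat and projective over $\ZZ$, and therefore
\begin{equation}\label{eq:dim}
\dim J_k\leq Nr
\end{equation}
for every algebraically closed field $k$.

Let $x:J\to\PP^N$ be the first projection and let $\cZ\subset J\times\PP^N$ be the universal subscheme.
The $r$th power of the ideal of the graph of $x$ vanishes on $\cZ$, since this is a closed condition that holds over $R$.
Thus a point of $J_k$ is a pair $(x,Z)$, where $Z$ is a subscheme of length $r$ supported at $x$.
We put
\[ E_j=\mathrm{pr}_{J*}\,\OO_\cZ(j),\qquad W=\det E_0,\qquad H=x^*\OO(1). \]
The sheaves $E_j$ are locally free of rank $r$, and their formation commutes with base change.
We call $W$ the \emph{Wronskian bundle}.

By a \emph{test curve} we mean a morphism $\ga:\Gamma\to J_k$ from a smooth connected projective curve over $k$.
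To it we attach the numbers
\[ w=\deg\ga^*W,\qquad h=\deg\ga^*H\geq0, \]
and we write again $x:\Gamma\to\PP^N$ for the induced map.
A form $\mu$ of degree $e$ gives a section $\mu|_\cZ$ of $\ga^*E_e$ and a section $\mu(x)$ of $\ga^*H^{e}$.

Call a vector bundle on $\Gamma$ \emph{semipositive} if all its quotient sheaves have non-negative degree.
Globally generated bundles are semipositive, and the property passes to quotients and extensions.

\begin{lem}\label{lem:bundles}
Let $\ga$ be a test curve.
\begin{enumerate}[\upshape (i)]
\item The bundle $\ga^*(E_j\otimes H^{-e})$ has degree $w+r(j-e)h$.
\item It is semipositive if $j-e\geq 2r$.
\end{enumerate}
\end{lem}

\begin{proof}
The cycle of the one-dimensional scheme $\cZ_\Gamma\subset\Gamma\times\PP^N$ is $r$ times the graph of $x$.
Hence $\chi(\OO_{\cZ_\Gamma}(j))=\chi(\OO_{\cZ_\Gamma})+jrh$, which gives~(i).

The bundle $E_j$ is a quotient of the pullback by $x$ of the bundle of principal parts of order $r-1$ of $\OO(j)$.
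The latter has a filtration with quotients $\mathrm{Sym}^i\Omega_{\PP^N}\otimes\OO(j)$, where $0\leq i<r$.
As $\Omega_{\PP^N}(2)$ is globally generated, (ii) follows.
\end{proof}

For a closed subscheme $X\subset\PP^N_k$, let $J(X)\subset J_k$ be the closed subscheme defined by the condition $Z\subset X$.
We say that $X$ is \emph{$W_r$-ample} if $W$ is ample on $J(X)$.

\begin{prop}\label{prop:open}
\leavevmode
\begin{enumerate}[\upshape (i)]
\item If there is an $\eps>0$ such that $w\geq\eps h$ for every test curve in $J(X)$, then $X$ is $W_r$-ample.
\item In a family of closed subschemes of $\PP^N$ over a noetherian base, the $W_r$-ample geometric fibres lie over an open subset of the base, and all geometric fibres over this subset are $W_r$-ample.
\end{enumerate}
\end{prop}

\begin{proof}
The Hilbert scheme embeds in the Grassmannian of $r$-dimensional quotients of $H^0(\PP^N,\OO(r))$ by \cite{Got78}, and $J$ is finite over the Hilbert scheme.
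So $\det E_r$ is ample.
By Lemma~\ref{lem:bundles} it is numerically equivalent to $W+r^2H$.
Under the hypothesis of~(i) the class
\[ (r^2+\eps)W=r^2(W-\eps H)+\eps(W+r^2H) \]
is the sum of a nef class and an ample class, and hence it is ample.

In a family, the schemes $J(X)$ are the fibres of a proper morphism.
Thus (ii) is the openness of ampleness \cite[9.6.4]{EGA}.
\end{proof}

We apply (ii) to the projective space over $\ZZ$ that parameterizes the hypersurfaces of degree $d$.
If one hypersurface over $k$ is $W_r$-ample, then so is a general one, both in the characteristic of $k$ and in characteristic zero.

\begin{prop}\label{prop:hyp}
Let $X\subset\PP^N_k$ be a $W_r$-ample variety.
\begin{enumerate}[\upshape (i)]
\item $X$ is algebraically hyperbolic.
\item If $k=\CC$ and $X$ is smooth of dimension at least $2$, then $X$ is Kobayashi hyperbolic.
\end{enumerate}
\end{prop}

\begin{proof}
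Choose $m>0$ such that $W^{m}\otimes H^{-1}$ is globally generated on $J(X)$.

(i) Let $f:\Gamma\to X$ be the normalization of an integral curve $C$ of geometric genus $g$.
Let $\Delta_r\subset\Gamma\times\Gamma$ be defined by the $r$th power of the ideal of the diagonal.
As $f$ is birational onto $C$, the map $\mathrm{id}\times f:\Delta_r\to\Gamma\times\PP^N$ is a closed immersion over a dense open subset of $\Gamma$.
The resulting rational map extends to a test curve $\ga:\Gamma\to J(X)$ with $h=\deg(C)$.

Since $\Delta_r$ is flat over $\Gamma$, the map $\mathrm{id}\times f$ factors through $\cZ_\Gamma$.
We get a homomorphism $\ga^*E_0\to\mathrm{pr}_{1*}\OO_{\Delta_r}$ that is generically bijective.
Its target has a filtration with quotients $\omega_\Gamma^{i}$, where $0\leq i<r$.
Therefore
\[ \binom r2(2g-2)\geq w\geq \frac{\deg(C)}{m}. \]

(ii) By Brody's theorem \cite{Bro78} it suffices to show that every holomorphic map $f:\CC\to X$ is constant.
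Otherwise we may assume that $f'(0)\neq0$.
Then the $(r-1)$-jet of $f$ at $0$ defines a point of $J(X)$, and some section $s$ of $W^m\otimes H^{-1}$ does not vanish there.

Let $R(X)\subset R_\CC$ be the variety of $(r-1)$-jets of $X$ with non-zero first derivative.
Over $R(X)$ the basis $1,t,\dots,t^{r-1}$ trivializes $E_0$.
In this trivialization a local section $g_1\wedge\dots\wedge g_r$ of $W$ becomes the determinant of the Taylor coefficients of the $g_i$ along the jet, which has weight $\binom r2$ under reparameterizations.
So $s$ pulls back to a section of $\OO_X(-1)$ over $R(X)$ of weight $m\binom r2$.
The complement of $R(X)$ in the bundle of all jets has codimension $\dim X\geq2$.
Hence this section extends to an invariant jet differential with values in $\OO_X(-1)$ that does not vanish along $f$.
This contradicts the fundamental vanishing theorem, by which a jet differential with values in the inverse of an ample bundle vanishes along every entire curve \cite[Corollary~7.9]{Dem97}, \cite{SY97}.
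\end{proof}

\section{Linear relations among the terms of an equation}\label{sec:relations}

Let $k$ be an algebraically closed field.
The hypersurfaces we shall use have equations
\[ G_1m_1+\dots+G_Mm_M=0, \]
where the $m_j$ are fixed forms of a common degree and the $G_j$ are general forms of degree $\de$.
If $Z$ lies on such a hypersurface, then the restrictions of the terms to $Z$ satisfy a linear relation.
We first show that they cannot satisfy many.

\begin{prop}\label{prop:few}
Let $r'$ be an integer such that $r'-M+2N>r/2$.
Then general forms $G_1,\dots,G_M$ of degree $\de$ have the following property.
For every $(x,Z)\in J_k$ such that $Z$ imposes at least $r'$ conditions on forms of degree $\de$, the elements
\[ G_jm_j|_Z,\qquad\text{where } m_j(x)\neq0, \]
satisfy fewer than $2N$ independent linear relations.
\end{prop}

\begin{proof}
Fix such a point $(x,Z)$.
If $m_j(x)\neq0$ then multiplication by $m_j$ is bijective on $Z$, and so $G_jm_j|_Z$ ranges over a vector space of dimension at least $r'$ as $G_j$ varies.

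If there are $2N$ independent relations, then $2N$ of the elements lie in the span of the others, which has dimension at most $M-2N$.
Once these $2N$ indices and the other forms are chosen, each of the $2N$ corresponding forms must satisfy at least $r'-M+2N$ linear conditions.
Thus the tuples $(G_j)$ that fail at $(x,Z)$ form a set of codimension at least
\[ 2N(r'-M+2N)>Nr. \]
The pairs consisting of a point and a tuple that fails there form a constructible set.
By \eqref{eq:dim} its projection to the space of tuples is not dense.
\end{proof}

Now let $\Gamma$ be a smooth connected projective curve, with function field $K$.
A subspace $U\subset K^M$ is the generic fibre of a unique subbundle $\cU\subset\OO_\Gamma^M$, and its \emph{height} is
\[ \hgt(U)=-\deg\cU=\deg(\OO_\Gamma^M/\cU)\geq0. \]
The height of the line spanned by a vector $v$ is the degree of the map $\Gamma\to\PP^{M-1}$ defined by $v$.
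The height of a hyperplane equals that of the line spanned by its vector of coefficients.

Suppose that $x:\Gamma\to\PP^N$ has degree $h$, and that the entries of $v\neq 0$ are the values at $x$ of forms of degree $e$.
Here and below we regard such values as elements of $K$ by fixing homogeneous coordinates of $x$ in $K$.
Then
\begin{equation}\label{eq:forms}
\hgt(Kv)\leq eh,\quad\text{with equality if the forms have no common zero in $\PP^N$.}
\end{equation}

\begin{prop}\label{prop:height}
Let $s_1,\dots,s_M$ be sections of a semipositive bundle $\cE$ on $\Gamma$, and assume that the space $U\subset K^M$ of their $K$-linear relations has dimension less than $2N$.
Let $v\neq0$ be the image of an element of $U$ under a coordinate projection $K^M\to K^{M'}$.
If the line $Kv$ is an intersection of hyperplanes of height at most $c$, where $c\geq 0$, then
\[ \deg\cE\geq\hgt(Kv)-(2N-2)c. \]
\end{prop}

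\begin{proof}
A subsheaf of a semipositive bundle has degree at most that of the bundle.
As $\OO_\Gamma^M/\cU$ is a subsheaf of $\cE$, we have $\hgt(U)\leq\deg\cE$.

Let $U'\subset K^{M'}$ be the image of $U$.
The kernel of $\cU\to\OO_\Gamma^{M'}$ is a subsheaf of a trivial bundle and has degree at most zero.
So the image of $\cU$, and a fortiori its saturation, has degree at least $\deg\cU$.
This means that $\hgt(U')\leq\hgt(U)$.

For any two subspaces $U_1,U_2\subset K^{M'}$, the sheaf $\cU_1/(\cU_1\cap\cU_2)$ embeds in the globally generated bundle $\OO_\Gamma^{M'}/\cU_2$, whence
\[ \hgt(U_1\cap U_2)\leq\hgt(U_1)+\hgt(U_2). \]
Since $v\in U'$ and $\dim U'\leq2N-1$, at most $2N-2$ of the given hyperplanes suffice to cut $U'$ down to $Kv$.
Therefore $\hgt(Kv)\leq\hgt(U')+(2N-2)c$.
\end{proof}

\section{Hypersurfaces attached to a graph}\label{sec:graph}

To apply Proposition~\ref{prop:height} we need forms without common zeros that are linked by relations of small degree.
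We start from powers of linear forms and join them by chains of monomials in which consecutive members differ little.
Some of the linear forms may vanish along a test curve, and so the chains must be arranged in a graph that survives the loss of some vertices.
A standard counting argument provides such a graph with few edges.

\begin{lem}\label{lem:graph}
There is a graph with $4N$ vertices and at most $32N$ edges such that, after the removal of any set of at most $N$ vertices, some connected component has more than $N$ vertices.
\end{lem}

\begin{proof}
Choose $32N$ ordered pairs of vertices independently and uniformly, and take them as edges, discarding loops and repetitions.
Two given disjoint sets of $N$ vertices are joined by no edge with probability $(7/8)^{32N}$.
The number of pairs of such sets is at most $(4N)!/(N!\,N!\,(2N)!)\leq64^N$.
Since $(7/8)^{32}<1/64$, there is a graph in which any two such sets are joined by an edge.

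Remove at most $N$ vertices from this graph, so that at least $3N$ remain.
If all components had at most $N$ vertices, then some union of components would have between $N$ and $2N-1$ vertices.
No edge would join it to the more than $N$ other remaining vertices, a contradiction.
\end{proof}

\begin{thm}\label{thm:graph}
Let $k$ be an algebraically closed field, $r=256N^2$ and $d\geq4\cdot10^5N^4$.
Then a general hypersurface of degree $d$ in $\PP^N_k$ is $W_r$-ample, and hence algebraically hyperbolic.
\end{thm}

\begin{proof}
By Propositions~\ref{prop:open} and~\ref{prop:hyp} it is enough to construct one $W_r$-ample hypersurface.
Put $e=d-3r$.
As $6r^2=393216N^4$, we have $e>6r^2$.

Take a graph as in Lemma~\ref{lem:graph}, and attach to its vertices linear forms $\ell_1,\dots,\ell_{4N}$, any $N+1$ of which are linearly independent.
We define pairs of forms $(\mu_j,\nu_j)$ of degrees $e$ and $2$.
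Each vertex $i$ contributes the pair
\[ (\ell_i^{\,e},\ \ell_i^2), \]
and each edge $\{i,i'\}$ with $i<i'$ contributes the pairs
\[ (\ell_i^{\,e-a_s}\ell_{i'}^{\,a_s},\ \ell_i\ell_{i'}),\qquad\text{where } a_s=\lfloor se/4N\rfloor \text{ and } 0<s<4N. \]
The number of pairs is $M\leq4N+32N(4N-1)\leq r/2$.
Set $m_j=\mu_j\nu_j^{\,r}$.
Every scheme of length $r$ imposes $r$ conditions on forms of degree $r$.
So we can choose forms $G_j$ of degree $\de=r$ as in Proposition~\ref{prop:few}, with $r'=r$.
Let $X$ be the hypersurface of degree $d$ given by
\[ \sum_j G_j\,\mu_j\,\nu_j^{\,r}=0. \]

Let $\ga:\Gamma\to J(X)$ be a test curve, and let $K=k(\Gamma)$.
Locally on $\Gamma$ we trivialize $\OO(1)$ by a linear form that does not vanish at $x$.
Then every linear form $\ell$ satisfies $\ell|_\cZ=\ell(x)+\theta$ with $\theta^r=0$.
The binomial formula shows that
\begin{equation}\label{eq:div}
\ell^{\,a+r}|_\cZ\ \text{ is divisible by }\ \ell(x)^{a+1}\qquad\text{for all } a\geq0.
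\end{equation}
Call an index $j$ \emph{active} if $\nu_j(x)$ is not identically zero on $\Gamma$.
By \eqref{eq:div} the other terms of the equation vanish on $\cZ_\Gamma$, while for each active $j$ the quotient
\[ s_j=\frac{G_jm_j|_\cZ}{\mu_j(x)} \]
is a regular section of $\cE=\ga^*(E_d\otimes H^{-e})$.
According to Lemma~\ref{lem:bundles}, this bundle is semipositive of degree $w+3r^2h$.

Proposition~\ref{prop:few}, applied at a general point of $\Gamma$, shows that the $s_j$ satisfy fewer than $2N$ independent relations over $K$.
As $\cZ_\Gamma\subset\Gamma\times X$, one relation is
\[ \sum_{j\text{ active}}\mu_j(x)\,s_j=0. \]

At most $N$ of the forms $\ell_i$ vanish identically on $x(\Gamma)$.
Remove the corresponding vertices, and choose a component with more than $N$ vertices.
Let $v$ be the vector of those $\mu_j(x)$ that come from the vertices and edges of this component.
All its entries are non-zero.
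Among the corresponding forms $\mu_j$ are the $e$th powers of $N+1$ independent linear forms, and so $\hgt(Kv)=eh$ by \eqref{eq:forms}.

Along an edge $\{i,i'\}$, including its two ends, the ratio of consecutive entries of $v$ is $(\ell_{i'}(x)/\ell_i(x))^a$ with $a\leq\lceil e/4N\rceil$.
Prescribing this ratio defines a hyperplane of height at most $\lceil e/4N\rceil h$.
Since the component is connected, these hyperplanes intersect in the line $Kv$.
Proposition~\ref{prop:height} now yields
\[ w+3r^2h\geq eh-(2N-2)\lceil e/4N\rceil h\geq\tfrac12eh, \]
where the last inequality holds because $e\geq4N^2$.
As $e/2>3r^2$, we conclude from Proposition~\ref{prop:open} that $X$ is $W_r$-ample.
\end{proof}

\begin{cor}\label{cor:finite}
Fix $N\geq3$ and $d\geq4\cdot10^5N^4$.
Among the hypersurfaces of degree $d$ in $\PP^N$ over a finite field $\FF_Q$, the proportion of those that are algebraically hyperbolic over $\ov\FF_Q$ is $1-O(1/Q)$, uniformly in the characteristic.
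\end{cor}

\begin{proof}
The hypersurfaces that are singular or not $W_r$-ample form a closed subset of a projective space over $\ZZ$ that contains no fibre.
Choose finitely many forms defining this subset.
Modulo each prime one of them is non-zero, and it vanishes on a proportion $O(1/Q)$ of the $\FF_Q$-points.
\end{proof}

\begin{cor}\label{cor:ambient}
Let $L$ be a very ample line bundle on a smooth projective variety $V$ of dimension $n\geq3$ over $k$, and let $d\geq4\cdot10^5(2n+1)^4$.
Then a general member of $|L^d|$ is algebraically hyperbolic.
If $k=\CC$ then it is Kobayashi hyperbolic.
\end{cor}

\begin{proof}
Embed $V$ in $\PP^{2n+1}$ by sections of $L$.
A general hypersurface $X$ of degree $d$ is $W_r$-ample, where $r=256(2n+1)^2$.
Hence so is the divisor $V\cap X\in|L^d|$, because $J(V\cap X)\subset J(X)$.
Now apply Proposition~\ref{prop:open}~(ii) to the family $|L^d|$, whose general member is smooth, and then Proposition~\ref{prop:hyp}.
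\end{proof}

\section{Hypersurfaces built from Frobenius powers}\label{sec:frob}

The exponent $4$ in Theorem~\ref{thm:graph} comes from the term $3r^2h$ in the degree of $\cE$.
In characteristic $p$ this term can be reduced.
If $q\geq r$ is a power of $p$, then $q$th powers are constant on $Z$, and so nothing is lost on dividing by them.
Moreover, $Z$ then lies on a hypersurface of degree only $\de$, which allows us to bound its regularity by a number much smaller than $r$.

\begin{thm}\label{thm:frob}
Let $r=9N^2$ and let $q\geq r$ be a power of a prime $p$.
Suppose that
\[ d=q(4Nn+b)+\de, \]
where $n\geq1$, $b\geq0$ and $\de\geq10N$ are integers satisfying
\begin{equation}\label{eq:cond}
2q(n-b)\geq9N(\de+N).
\end{equation}
Then a general hypersurface of degree $d$ in $\PP^N$ is $W_r$-ample, both in characteristic $p$ and in characteristic zero.
\end{thm}

\begin{proof}
It suffices to construct one example over an algebraically closed field $k$ of characteristic $p$.
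Put $e=4Nn+b$ and $M=4N^2+N+1$, and choose $\zeta\in k^*$ of order at least $M$.
In terms of the coordinates $x_0,\dots,x_N$ and an auxiliary variable $t$ we define
\[ y(t)=\sum_{i=0}^Nx_i^nt^i,\qquad z(t)=\sum_{i=0}^Nx_i^bt^i,\qquad
Y(t)=z(t)\prod_{s=0}^{4N-1}y(\zeta^st)=\sum_{j=0}^{M-1}\mu_jt^j. \]
The $\mu_j$ are forms of degree $e$.
They have no common zero, since at every point of $\PP^N$ the polynomials $y$ and $z$ are non-zero.

The polynomial $P=Y$ satisfies
\begin{equation}\label{eq:diff}
P(\zeta t)\,z(t)\,y(t)=P(t)\,z(\zeta t)\,y(\zeta^{4N}t).
\end{equation}
This is a system of linear equations for the coefficients of a polynomial $P$ of degree less than $M$, and its entries are forms of degree $n+b$.
At every point of $\PP^N$, over any extension of $k$, its solutions are the scalar multiples of $Y$.
Indeed, for a solution $P$ the rational function $P/Y$ is invariant under $t\mapsto\zeta t$ and has degree less than the order of $\zeta$, so it is constant.
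(This use of $t\mapsto\zeta t$ in place of a derivative is borrowed from the folded Wronskians of coding theory; see \cite{GK16}.)

Let $G_0,\dots,G_{M-1}$ be general forms of degree $\de$, and let $X$ be the hypersurface of degree $d$ given by
\[ \sum_jG_j\,\mu_j^{\,q}=0. \]
Let $(x,Z)\in J_k$.
Choose homogeneous coordinates of $x$ and a linear form $\ell$ with $\ell(x)=1$.
As $q\geq r$, we have
\begin{equation}\label{eq:const}
\mu_j^{\,q}|_Z=\mu_j(x)^q\,\ell^{\,qe}|_Z.
\end{equation}
Thus $Z$ lies on $X$ if and only if it lies on the zero scheme $X_x$ of the form $\sum_j\mu_j(x)^qG_j$, which has degree $\de$.
For each $x$ this form depends linearly and surjectively on $(G_j)$.
Since $x$ varies in a space of dimension $N$, Lemma~\ref{lem:curves} below shows that for general $(G_j)$ no $X_x$ contains a curve of degree less than $N$.
By Lemma~\ref{lem:reg} below, every point $(x,Z)$ of $J(X)$ therefore has the following two properties.
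\begin{enumerate}[(a)]
\item $Z$ imposes at least $r'=r-\binom{N-1}2$ conditions on forms of degree $\de$.
\item $Z$ imposes $r$ conditions on forms of degree $\de+N$.
\end{enumerate}
As $r'-M+2N=\frac12(9N^2+5N-4)>r/2$, we may also assume that the conclusion of Proposition~\ref{prop:few} holds for the forms $m_j=\mu_j^{\,q}$.

Let $\ga:\Gamma\to J(X)$ be a test curve, and let $K=k(\Gamma)$.
By~(b) the bundle $\cE=\ga^*E_{\de+N}$ is globally generated, and by Lemma~\ref{lem:bundles} its degree is $w+r(\de+N)h$.
Choose a linear form $\ell$ that is not identically zero on $x(\Gamma)$.
For each $j$ such that $\mu_j(x)$ is not identically zero, consider the section
\[ s_j=\ell^NG_j|_\cZ \]
of $\cE$.
By (a), \eqref{eq:const} and Proposition~\ref{prop:few}, these sections satisfy fewer than $2N$ independent relations over $K$.
One relation is the vector $v$ of the non-zero $\mu_j(x)^q$, and $\hgt(Kv)=qeh$.

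Raise the entries of the system \eqref{eq:diff} to the $q$th power.
This preserves its rank over $K$, and so the solutions become the multiples of $(\mu_j(x)^q)_j$.
On omitting the unknowns for which $\mu_j(x)=0$, we see that $Kv$ is an intersection of hyperplanes of height at most $q(n+b)h$.
Proposition~\ref{prop:height} gives
\begin{align*}
w+9N^2(\de+N)h&\geq q\big(4Nn+b-(2N-2)(n+b)\big)h\\
&\geq 2Nq(n-b)h+2qnh.
\end{align*}
In view of \eqref{eq:cond} we obtain $w\geq2qnh$, and $X$ is $W_r$-ample by Proposition~\ref{prop:open}.
\end{proof}

It remains to prove the two lemmas.
Both hold over any algebraically closed field $k$.

\begin{lem}\label{lem:curves}
If $\de\geq10N$, then the forms of degree $\de$ that vanish on some integral curve of degree less than $N$ in $\PP^N$ form a constructible set of codimension greater than $N$.
\end{lem}

\begin{proof}
The set is constructible because these curves form a bounded family.
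Let $F$ be the generic point of a component of its closure, regarded as a form over an algebraically closed extension of $k$.
Let $C$ be an integral curve of degree $a<N$ on which $F$ vanishes.

After a general linear change of coordinates over $k$, the first three coordinates map $C$ birationally onto a plane curve $C'$ of degree $a$.
The curve $C'$ and its normalization are defined over an algebraically closed field of transcendence degree at most $a(a+3)/2$ over $k$.
The other $N-2$ coordinates are sections of the pullback of $\OO_{C'}(1)$ to the normalization, whose space of sections has dimension at most $a+1$.
So $C$ is defined over a field of transcendence degree at most $a(a+3)/2+(N-2)(a+1)$.

On the other hand, $C$ imposes at least as many conditions on forms of degree $\de$ as $C'$ does in the plane, namely $a\de-a(a-3)/2$.
Hence the codimension of the component is at least
\[ a\de-a^2-(N-2)(a+1)\geq a(\de-a-2N)>N.\qedhere \]
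\end{proof}

For the second lemma we recall special cases of the theorems of Macaulay and Gotzmann \cite[Theorems~4.2.10 and~4.3.3]{BH98}.
Let $(a_j)$ be the Hilbert function of the quotient of a polynomial ring by a homogeneous ideal $I$, and suppose that $a_j\leq j$ for some $j\geq1$.
Then $a_{j+1}\leq a_j$.
If equality holds, then the quotient by the ideal generated by $I_j$ has dimension $a_j$ in all degrees $\geq j$.
The way we use these facts is familiar from \cite{BGM94}.

\begin{lem}\label{lem:reg}
Let $Z\subset\PP^N$ be a finite scheme of length $r=9N^2$.
Assume that $Z$ lies on a hypersurface of degree $\de\geq10N$ that contains no curve of degree less than $N$.
Then $Z$ imposes at least $r-\binom{N-1}2$ conditions on forms of degree $\de$, and $r$ conditions on forms of degree $\de+N$.
\end{lem}

\begin{proof}
Let $I\subset S=k[x_0,\dots,x_N]$ be the saturated ideal of $Z$, and let $\ell$ be a linear form that vanishes at no point of $Z$.
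The Hilbert function $(a_j)$ of $S/(I,\ell)$ is the first difference of that of $Z$.
In particular it does not depend on $\ell$, and $\sum_ja_j=r$.

If $a_\de\geq N$, then Macaulay's inequality forces $a_j\geq\min(j+1,N)$ for all $j\leq\de$, and so
\[ r\geq N(\de+1)-\tbinom N2>9N^2, \]
which is absurd.
Therefore $a_\de\leq N-1$, and the sequence is non-increasing from $j=\de$ on.

Suppose that $a_{j+1}=a_j>0$ for some $j\geq\de$, and let $B$ be the scheme defined by $I_j$.
By Gotzmann's theorem, applied in $S/(\ell)$, the scheme $B$ meets a general hyperplane in a finite scheme of length $a_j$.
Hence $B$ contains a curve of degree at most $a_j<N$.
This is impossible, because $j\geq\de$ and so $B$ lies on the given hypersurface.

Thus the sequence decreases strictly until it reaches zero, that is,
\[ a_{\de+i}\leq\max(N-1-i,\,0)\qquad\text{for all } i\geq0. \]
Both assertions follow on summing.
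\end{proof}

\begin{cor}\label{cor:degrees}
Let $N\geq3$ and $r=9N^2$, and let $p$ be a prime.
A general hypersurface of degree $d$ in $\PP^N$ is $W_r$-ample, in characteristic $p$ and in characteristic zero, in each of the following cases.
\begin{enumerate}[\upshape (i)]
\item $d\geq360\,pN^4$.
\item $d=4Nnq+10N$, where $n\geq1$ and $q$ is a power of $p$ with $2q\geq99N^2$.
\end{enumerate}
\end{cor}

\begin{proof}
Item (ii) is the case $b=0$, $\de=10N$ of Theorem~\ref{thm:frob}.

For (i), choose a power $q$ of $p$ with $9N^2\leq q<9pN^2$.
Then $d\geq40N^2q+10N$, and so we can write $d=q(4Nn+b)+\de$ with
\[ 10N\leq\de<q+10N,\qquad 0\leq b<4N,\qquad n\geq10N. \]
Since $N\geq3$ we have $(3N+2)q\geq99N^2$.
It follows that
\[ 2q(n-b)\geq(12N+2)q\geq9N(q+11N)\geq9N(\de+N), \]
which is condition \eqref{eq:cond}.
\end{proof}

Theorem~\ref{thm:complex} now follows from Proposition~\ref{prop:hyp}.
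For its first item we take $p=2$.
For the last assertion of its second item we take a power $q$ of $2$ with $99N^2/2\leq q<99N^2$, so that $4Nq+10N\leq400N^3$.

\begin{rem}
For an arbitrary degree $d$ the remainder $\de$ may be as large as $q$, and then condition \eqref{eq:cond} forces $d$ to be of order at least $N^4$.
This is the only reason why the cubic bound is restricted to particular degrees.
\end{rem}

\end{document}
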